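\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Mat}{\mathsf{Mat}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\hat}{\widehat}

\begin{document}

\title{Recovering Orthogonally Decomposable Tensors\\ from Arbitrary Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
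We study how large a perturbation of an orthogonally decomposable tensor can be if its singular values and vectors are to remain computable. Let the tensor have order $p\ge3$ and dimension $d$, and let the perturbation be arbitrary with spectral norm at most $\sigma$. We show that every component whose singular value exceeds $d^{(p-2)/4+o(1)}\sigma$ can be recovered in time $\exp(d^{o(1)})$, with errors that depend neither on $d$ nor on the other singular values. Earlier methods with this running time need the exponent $(p-2)/2$. The new exponent is the one conjectured to be optimal already for Gaussian noise. The main ingredient is a new bound for the best separable state problem: the sum-of-squares relaxation of level $d^{o(1)}$ distinguishes a constant value from a value $d^{-o(1)}$. For a value $d^{-\varepsilon}$, the best previous bound on the level was $O(d^{(1-\varepsilon)/2})$.
\end{abstract}

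\section{Introduction}

The singular value decomposition of a matrix is useful for two reasons. It is stable under perturbation, and it can be computed no matter how the perturbation arose. For higher-order tensors these properties come apart. Even the leading singular value is NP-hard to compute \citep{HL13}, so a decomposition can be well determined by the data and still be out of reach. This article concerns orthogonally decomposable (odeco) tensors, which underlie many spectral methods in statistics and machine learning \citep{AGHKT14}. Their stability is well understood. Our goal is to find how much noise an algorithm can tolerate.

An odeco tensor of order $p\ge3$ and dimension $d$ has the form
\begin{equation}\label{eq:odeco}
\sT=\sum_{k=1}^d\lambda_k\,u_k^{(1)}\otimes\cdots\otimes u_k^{(p)},
\end{equation}
where $\lambda_1\ge\cdots\ge\lambda_d\ge0$ and $u_1^{(q)},\dots,u_d^{(q)}$ is an orthonormal basis of $\RR^d$ for each $q$. We observe $\sX=\sT+\sE$. All that is known about $\sE$ is a bound $\sigma$ on its spectral norm
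\[
\|\sE\|=\max_{\|x_1\|=\cdots=\|x_p\|=1}\langle\sE,x_1\otimes\cdots\otimes x_p\rangle .
\]
\citet{AY20} proved that if $\hat\sT$ is any odeco tensor within $O(\sigma)$ of $\sX$, then after relabelling
\begin{equation}\label{eq:AY}
|\hat\lambda_k-\lambda_k|\le C\sigma,\qquad
\max_{q}\sin\angle\big(\hat u_k^{(q)},u_k^{(q)}\big)\le \frac{C\sigma}{\lambda_k}.
\end{equation}
These bounds involve neither the dimension nor the gaps between singular values. They do not say how to find $\hat\sT$. \citet{AY20} single out this difficulty, and \citet{JGKA19} list the search for the most robust decomposition algorithm as an open problem.

We show that the accuracy \eqref{eq:AY} can be achieved in time $\exp(d^{o(1)})$ for every $k$ with
\begin{equation}\label{eq:threshold}
\lambda_k\ \ge\ d^{(p-2)/4+o(1)}\,\sigma .
\end{equation}
Both terms $d^{o(1)}$ are of the form $\exp(C\sqrt{\log d})$. There is no condition on the rank of $\sT$ or on the ratios of its singular values, and $\sE$ may be chosen by an adversary who knows $\sT$.

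The exponent in \eqref{eq:threshold} is familiar from the random case. If $\sE$ has independent standard normal entries, then $\|\sE\|\asymp\sqrt d$ and \eqref{eq:threshold} reads $\lambda_k\ge d^{p/4+o(1)}$. This is the algorithmic threshold of tensor principal component analysis \citep{RM14,HSS15}. Going below it by a power of $d$ is conjectured to take time $\exp(d^{\Omega(1)})$, even in rank one \citep{HKPRSS17,KWB19,PR20}. Under that conjecture our exponent is optimal. In time $\exp(d^{o(1)})$, the worst perturbation of a given spectral norm is then no harder than a Gaussian one.

To our knowledge, earlier guarantees for arbitrary noise do not get below the exponent $(p-2)/2$ in this time. For $p=3$, the analysis of power iteration by \citet{AGHKT14} requires a ratio $\lambda_k/\sigma$ of the order of the rank. \citet{MSS16} for $p=3$ and \citet{SS17} for $p=4$ tolerate noise whose matricization has norm a small multiple of the signal, which in the worst case costs a factor $d^{(p-2)/2}$. The greedy method of \citet{MHG17} loses no power of $d$, but it calls for exact solutions of constrained rank-one approximation problems. General algorithms for rank-one approximation achieve the ratio $(d/\ell)^{(p-2)/2}$ in time $d^{O(\ell)}$ \citep{BGGLT17,HKPT24}, so they reach the exponent $(p-2)/4$ only at $\ell=\sqrt d$. Table~\ref{tab:compare} gives a summary.

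\begin{table}[htbp]
\centering
\caption{Signal-to-noise ratio needed under arbitrary perturbation, up to constant factors. The first three rows refer to symmetric tensors of full rank with equal singular values.}\label{tab:compare}
\medskip
\begin{tabular}{l|cc}\hline\hline
 & $\lambda_k/\|\sE\|$ & Time\\ \hline
Power iteration ($p=3$) & $d$ & polynomial\\
Matricized noise bounds ($p=3,4$) & $d^{(p-2)/2}$ & polynomial\\
Exact rank-one approximation & $1$ & NP-hard steps\\
Theorem~\ref{th:main} (all $p\ge3$) & $d^{(p-2)/4+o(1)}$ & $\exp(d^{o(1)})$\\ \hline
\end{tabular}
\end{table}

The proof has two parts. We first show that under \eqref{eq:threshold} the leading component lies close to a singular subspace of an explicit matrix, and that the noise alone produces no rank-one tensor with appreciable projection on such a subspace. Locating a rank-one tensor near a subspace is the best separable state problem of quantum information theory \citep{HM13}. The second and harder part is a new result for that problem. We show that the sum-of-squares hierarchy distinguishes a subspace that nearly contains a rank-one tensor from one on which every rank-one unit tensor has projection at most $d^{-\varepsilon}$, and that it does so at level $d^{o(1)}$.

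The closest earlier work on this second part is as follows. For order two, \citet{BKS17} distinguish the value $1$ from $1-\varepsilon$ in time $\exp(\widetilde O(\sqrt d/\varepsilon^2))$, and \citet{JWX26} approximate the value to any constant accuracy in time $\exp(\widetilde O(\sqrt d))$. \citet{AHR26} distinguish $1$ from $\ell/d$ in time $d^{O(\sqrt\ell)}$. At the value $d^{-\varepsilon}$ this is $\exp(\widetilde O(d^{(1-\varepsilon)/2}))$, which we reduce to $\exp(d^{o(1)})$.

Two limitations should be stated at the outset. Our running time is below $\exp(d^\varepsilon)$ for every $\varepsilon>0$, but it is not polynomial. Also, the optimality of the exponent rests on the conjecture above. The recovery theorem itself is unconditional.

Section~2 presents the reduction, the bound for the relaxation and the recovery theorem. Section~3 draws consequences for nearly odeco tensors. Section~4 contains the proofs, with three lemmas deferred to the Appendix.

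\section{Recovery of Odeco Tensors}

We begin with notation, and then explain what matricization loses and what can be saved from it. This leads to a question about product vectors, whose answer gives the recovery theorem.

\subsection{Odeco Tensors}

Throughout, $d\ge2$ and
\[
L_d=\exp\big(\sqrt{\log d}\big).
\]
Every fixed power of $L_d$ is $d^{o(1)}$. Since $L_d\ge2$ and $\log d\le L_d^2$, constants and logarithms can be absorbed into such powers. In running times we count real arithmetic operations, and we charge a polynomial in the size of the input for a singular value decomposition or a semidefinite program.

For $\sT$ as in \eqref{eq:odeco} we have $\|\sT\|=\lambda_1$. For $S\subset[d]$, let $\sT_S$ be the sum of the terms with $k\in S$. A \emph{product vector} is a tensor product of unit vectors in $\RR^d$. We write $\times_q$ for contraction in mode $q$, and $\Mat_q$ for the matricization whose rows are indexed by mode $q$. A tensor $\sA$ of order $j$ has $d^{j-1}$ fibres in the first mode, each of length at most $\|\sA\|$. Hence
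\begin{equation}\label{eq:compare}
\|\sA\|_F\le d^{(j-1)/2}\|\sA\|,\qquad \|\Mat_q(\sA)\|\le d^{(j-2)/2}\|\sA\|\quad(j\ge2),
\end{equation}
where the second bound is the first one applied to $\sA\times_qx$.

We shall use the theorem of \citet{Wedin72} in the following form. If the two largest singular values of a matrix $A$ differ by $\gamma>0$, and $u,\tilde u$ are leading left singular vectors of $A$ and $\tilde A$, then
\begin{equation}\label{eq:wedin}
\sin\angle(u,\tilde u)\le 2\|A-\tilde A\|/\gamma .
\end{equation}

\subsection{Recovery via Matricization}

Consider $p=4$ and the noise $\sE_{ijkl}=\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. Its spectral norm is $3$, yet each of its square matricizations has norm $d+2$. An argument that controls the noise through these matrix norms must therefore lose a factor of order $d=d^{(p-2)/2}$. However, the large singular vector in this example is the identity matrix, which is far from rank one. On product vectors the matricized noise has size only of order $\sqrt d$. This gain is general.

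Let $s=\lfloor p/2\rfloor$. With a tensor $\sA$ of order $p$ we associate a matrix $M(\sA)$ acting on $(\RR^d)^{\otimes r}$, where $r=s$ for even $p$ and $r=2s$ for odd $p$. In both cases $r\ge2$. For $y=x_1\otimes\cdots\otimes x_s$ put $\sA_y=\sA\times_1x_1\cdots\times_sx_s$. If $p$ is even, set
\[
M(\sA)\,y=\sA_y .
\]
If $p$ is odd, view $\sA_y$ as a $d^s\times d$ matrix with columns indexed by mode $p$, and set
\[
M(\sA)(y\otimes y')=\sA_y\sA_{y'}^\top .
\]
Both formulas are extended by linearity. Contracting two copies of a tensor along one mode is a standard device for odd orders; see \citet{HSS15}.

For an odeco tensor this construction gives a singular value decomposition
\begin{equation}\label{eq:M0}
M(\sT)=\sum_{k=1}^d\mu_k\,\zeta_k\xi_k^\top,\qquad \xi_k=a_k^{(1)}\otimes\cdots\otimes a_k^{(r)},
\end{equation}
in which the $\zeta_k$ are product vectors as well. For even $p$ we have $\mu_k=\lambda_k$ and $a_k^{(q)}=u_k^{(q)}$. For odd $p$ we have $\mu_k=\lambda_k^2$ and $a_k^{(q)}=a_k^{(s+q)}=u_k^{(q)}$ for $q\le s$.

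\begin{proposition}\label{pr:matricize}
Let $\sX=\sT+\sE$ with $\sT\neq0$ odeco, and suppose that $\kappa:=d^{(p-2)/4}\|\sE\|/\lambda_1\le1$. Then $N=M(\sX)-M(\sT)$ satisfies
\[
\max\{\|N\xi\|,\|N^\top\xi\|\}\le3\kappa\mu_1
\]
for every product vector $\xi\in(\RR^d)^{\otimes r}$.
\end{proposition}

When $\kappa$ is small, $(\xi_1,\zeta_1)$ is thus an approximate singular pair of $M(\sX)$. It need not be a leading pair, because $N$ can have many singular values above $\mu_1$. But the singular subspace of $N$ for those values is nearly orthogonal to all product vectors. We need an algorithm that can tell the difference.

\subsection{Product Vectors Near a Subspace}

Let $x_1,\dots,x_r$ be blocks of $d$ variables each, and write $\xi=x_1\otimes\cdots\otimes x_r$. For a symmetric matrix $P$ acting on $(\RR^d)^{\otimes r}$, define
\[
h(P)=\max_{\|x_1\|=\cdots=\|x_r\|=1}\langle\xi,P\xi\rangle .
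\]
A \emph{pseudo-expectation of level $m$} is a linear functional $\pE$ on the polynomials of degree at most $2m$ in each block, such that
\[
\pE 1=1,\qquad \pE f^2\ge0,\qquad \pE\big[(\|x_q\|^2-1)f\big]=0
\]
whenever these expressions are defined. The sum-of-squares relaxation of $h(P)$ is
\[
h_m(P)=\max_{\pE\ \text{of level }m}\pE\langle\xi,P\xi\rangle .
\]
Evaluation at a point is a pseudo-expectation, so $h_m(P)\ge h(P)$. Computing $h_m(P)$ and a maximizer is a semidefinite program of size $d^{O(rm)}$.

\begin{theorem}\label{th:bss}
For every $r\ge2$ and $\alpha\in(0,1]$ there is a constant $C=C(r,\alpha)$ with the following property. If $0\preceq P\preceq I$ and $m\ge L_d^C$, then
\[
h_m(P)\ge\alpha\quad\Longrightarrow\quad h(P)\ge L_d^{-C}.
\]
In particular, the cases $h(P)\ge\alpha$ and $h(P)<L_d^{-C}$ can be distinguished in time $\exp(L_d^{O(1)})$.
\end{theorem}

The complex version follows by identifying $\mathbb C^d$ with $\RR^{2d}$, which changes only the constants.

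The usual way to round a pseudo-expectation is to condition it until its blocks are nearly independent. We take a different route and make the blocks exactly independent, by passing to the product of their marginals. This may destroy the mean of $\langle\xi,P\xi\rangle$. An entropy argument shows that it does not destroy a suitable high moment. It then remains to prove that, for independent blocks, high moments are controlled by the true maximum.

Let $\cP_m$ be the compact set of pseudo-expectations of level $m$ in a single block. A product $\pE_1\times\cdots\times\pE_r$ of elements of $\cP_m$ is a pseudo-expectation of level $m$, since its moment matrix is a tensor product of positive semidefinite matrices.

\begin{proposition}\label{pr:product}
For every $r$ there are constants $K$ and $C$ with the following property. Let $0<\delta\le1/2$, let $\delta I\preceq F\preceq I$, and let $t$ be a power of two. If $m\ge(t\delta^{-1}L_d)^C$, then all $\pE_1,\dots,\pE_r\in\cP_m$ satisfy
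\[
(\pE_1\times\cdots\times\pE_r)\,\langle\xi,F\xi\rangle^t\le\big(K\,h(F)\big)^t .
\]
\end{proposition}

Several ingredients of the proofs have precedents. Entropy arguments for symmetric extensions were developed by \citet{BCY11} and \citet{BH13}, and matrix Gaussian series were applied to best separable state by \citet{BH15}. Reweighting by Gaussian polynomials is due to \citet{BKS15}. The search for a scale at which growth stabilizes is common in additive combinatorics \citep{TV06}. The doubling argument for Proposition~\ref{pr:product} is modelled on the passage from a Poincar\'e inequality to exponential concentration in \citet{GM83}.

\subsection{Recovery under Arbitrary Perturbation}

Applying Theorem~\ref{th:bss} to a singular subspace of the noise $N$ shows that the relaxation cannot place much weight there. This gives a nearly optimal rank-one approximation.

\begin{proposition}\label{pr:init}
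For every $p\ge3$ and $\eta\in(0,1/2)$ there are a constant $C_1$ and a randomized algorithm that runs in time $\exp(L_d^{C_1})$ and maps a tensor $\sX$ to a product vector $v=v^{(1)}\otimes\cdots\otimes v^{(p)}$. If $\sX=\sT+\sE$ with $\sT\ne0$ odeco and $\lambda_1\ge L_d^{C_1}d^{(p-2)/4}\|\sE\|$, then
\[
\langle\sX,v\rangle\ge(1-\eta)\lambda_1
\]
with probability at least $1-4^{-d}$.
\end{proposition}

To recover the remaining components we deflate. Errors could accumulate in this process, and two measures prevent that. Each rough estimate is refined against the original tensor $\sX$, by a convex program that is insensitive to larger singular values. After each round, all refined estimates are orthogonalized afresh.

\begin{theorem}\label{th:main}
For every $p\ge3$ there are a constant $C$ and a randomized algorithm that takes a tensor $\sX$ and a number $\sigma>0$, runs in time $\exp(L_d^C)$, and returns an odeco tensor $\hat\sT$ with its decomposition. Suppose that $\sX=\sT+\sE$ with $\sT$ odeco and $\|\sE\|\le\sigma$. Then, with probability at least $1-2^{-d}$, the nonzero components of $\hat\sT$ can be labelled by a set $S\subset[d]$ so that
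\begin{equation}\label{eq:S}
S\supset\big\{k:\lambda_k\ge L_d^C\,d^{(p-2)/4}\sigma\big\},
\end{equation}
and for every $k\in S$
\begin{equation}\label{eq:main}
|\hat\lambda_k-\lambda_k|\le5p\,\sigma,\qquad
\max_{q}\sin\angle\big(\hat u_k^{(q)},u_k^{(q)}\big)\le\frac{18\,\sigma}{\lambda_k}.
\end{equation}
Moreover, $\|\hat\sT-\sT_S\|\le23p\,\sigma$.
\end{theorem}

The dimension enters only through \eqref{eq:S}. Once a singular value is above the threshold, its component is recovered as accurately as in \eqref{eq:AY}. Singular values below the threshold do no harm, and the algorithm returns no spurious components.

\section{Nearly Orthogonal Tensors}

Theorem~\ref{th:main} turns a bound on the spectral norm of the noise into an estimator. We illustrate this in one deterministic and one statistical setting.

\subsection{Odeco Approximation}

The bounds \eqref{eq:AY} require an odeco tensor within $O(\sigma)$ of $\sX$. The triangle inequality shows that Theorem~\ref{th:main} supplies one.

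\begin{corollary}\label{co:approx}
Under the assumptions of Theorem~\ref{th:main}, with probability at least $1-2^{-d}$,
\[
\|\hat\sT-\sX\|\le24p\,\sigma+\max\big(\{0\}\cup\{\lambda_k:\lambda_k<L_d^Cd^{(p-2)/4}\sigma\}\big).
\]
In particular, $\|\hat\sT-\sX\|\le24p\,\sigma$ if every nonzero singular value of $\sT$ is at least $L_d^Cd^{(p-2)/4}\sigma$.
\end{corollary}

\subsection{High Dimensional Tensor SVD}

Analyses of tensor SVD at the threshold $d^{p/4}$ typically rely on independent noise entries \citep{RM14,HSS15,ZX18}. Theorem~\ref{th:main} needs no independence, and it allows additional adversarial contamination.

\begin{corollary}\label{co:svd}
Let $\sX=\sT+\sG+\sE$ with $\sT$ odeco. Suppose that the random tensor $\sG$ satisfies $\mathbb P(|\langle\sG,v\rangle|>z)\le2e^{-z^2/2}$ for every product vector $v$ and every $z>0$. Suppose that $\|\sE\|\le\sqrt d$, where $\sE$ may depend on $\sT$ and $\sG$. There are a constant $C=C(p)$ and an estimator computable in time $\exp(L_d^C)$ such that, with probability at least $1-2^{1-d}$ and after relabelling,
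\[
|\hat\lambda_k-\lambda_k|\le C\sqrt d,\qquad
\max_q\sin\angle\big(\hat u_k^{(q)},u_k^{(q)}\big)\le\frac{C\sqrt d}{\lambda_k}
\]
for all $k$ with $\lambda_k\ge L_d^C\,d^{p/4}$.
\end{corollary}

The rate for the singular vectors is minimax optimal already for Gaussian noise and rank one \citep{ZX18,AY20}.

The same special case shows why the exponent in \eqref{eq:S} should be optimal. Suppose that it could be lowered by a fixed $\varepsilon>0$ with the running time still $\exp(d^{o(1)})$. Then Gaussian tensor principal component analysis could be solved in that time at $\lambda_1=d^{p/4-\varepsilon/2}$. At this signal strength, the low-degree analysis of \citet{KWB19} predicts that time $\exp(d^{\Omega(\varepsilon)})$ is necessary. The sum-of-squares lower bounds of \citet{HKPRSS17} and \citet{PR20} support the prediction.

\section{Proofs}

We use two elementary facts about a pseudo-expectation of level $m$. It obeys the Cauchy--Schwarz inequality, so that $(\pE f)^j\le\pE f^j$ when $j$ is a power of two and the degrees permit. Also, for $t\le m$ the matrix
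\[
\rho_t=\pE\,(\xi\xi^\top)^{\otimes t}
\]
is positive semidefinite with trace one, and its partial traces onto fewer copies of $\xi$ are the matrices $\rho_{t'}$ with $t'<t$.

\begin{proof}[Proof of Proposition~\ref{pr:matricize}]
Transposing $M(\sA)$ amounts to exchanging the first $s$ modes with the next $s$, so it suffices to bound $\|N\xi\|$. For a product vector $y$ of order $s$ we have $\|\sE_y\|\le\|\sE\|$ as tensors. If $p$ is even, \eqref{eq:compare} gives
\[
\|Ny\|=\|\sE_y\|_F\le d^{(s-1)/2}\|\sE\|=\kappa\lambda_1 .
\]
If $p$ is odd, then
\[
N(y\otimes y')=\sT_y\sE_{y'}^\top+\sE_y\sT_{y'}^\top+\sE_y\sE_{y'}^\top .
\]
Orthogonality gives $\|\sT_y\|_F\le\lambda_1$. By \eqref{eq:compare}, the matrix $\sE_y$ has operator norm at most $d^{(s-1)/2}\|\sE\|\le\kappa\lambda_1$ and Frobenius norm at most $d^{s/2}\|\sE\|$. The same bounds hold for $y'$. Since $s-\frac12=\frac{p-2}2$, the three terms have total Frobenius norm at most $(2\kappa+\kappa^2)\lambda_1^2\le3\kappa\mu_1$.
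\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bss}]
We deduce the theorem from Proposition~\ref{pr:product}, which is proved next. Adding blocks on which $P$ acts as the identity, we may assume that $r$ is a power of two. Let $\pE$ have level $m$ and satisfy $\tr(\rho_1P)\ge\alpha$. Let $\pE_q$ be its restriction to polynomials in $x_q$, and put $\pE^\times=\pE_1\times\cdots\times\pE_r$.

For positive semidefinite matrices of trace one, write $S(\rho)=-\tr\rho\log\rho$ and $D(\rho\|\omega)=\tr\rho(\log\rho-\log\omega)$. We need two standard facts; see \citet{Carlen10}. First, $D$ does not increase when the same partial trace is applied to both arguments. Second, for every symmetric $H$,
\begin{equation}\label{eq:gibbs}
\log\tr(\omega e^H)\ge\tr(\rho H)-D(\rho\|\omega).
\end{equation}
This is the Gibbs variational principle combined with the Golden--Thompson inequality.

\medskip\noindent\textbf{A scale with little correlation.}
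Let $J=\lceil\sqrt{\log d}\rceil$, and assume $m\ge r^J$. The numbers $S(\rho_t)/t$ lie in $[0,r\log d]$. Telescoping along $t=1,r,\dots,r^J$, we find $t\in\{1,r,\dots,r^{J-1}\}$ with
\[
\frac{S(\rho_t)}t-\frac{S(\rho_{rt})}{rt}\le\frac{r\log d}J\le r\sqrt{\log d}.
\]
Split the $rt$ copies of $\xi$ in $\rho_{rt}$ into $r$ groups of $t$ copies. Each group has marginal $\rho_t$, so
\[
D\big(\rho_{rt}\,\|\,\rho_t^{\otimes r}\big)=rS(\rho_t)-S(\rho_{rt})\le t\,r^2\sqrt{\log d}.
\]
In the $q$th group, keep the $t$ copies of $x_q$ and trace out all other factors. Up to the order of the factors, this maps $\rho_{rt}$ to $\rho_t$, and it maps $\rho_t^{\otimes r}$ to $\omega=\pE^\times(\xi\xi^\top)^{\otimes t}$. Therefore
\begin{equation}\label{eq:relent}
D(\rho_t\|\omega)\le t\,r^2\log L_d .
\end{equation}

\medskip\noindent\textbf{A large moment under the product.}
With $K\ge1$ from Proposition~\ref{pr:product}, set
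\[
\delta=\big(2KL_d^{r^2}\big)^{-1/\alpha},\qquad F=\delta I+(1-\delta)P .
\]
Concavity of the logarithm gives $\log F\succeq(\log\delta)(I-P)$, and hence $\tr(\rho_1\log F)\ge(1-\alpha)\log\delta$. Apply \eqref{eq:gibbs} with $\rho=\rho_t$ and $H=\log F^{\otimes t}$, for which $\tr(\rho_tH)=t\tr(\rho_1\log F)$. By \eqref{eq:relent},
\[
\pE^\times\langle\xi,F\xi\rangle^t=\tr(\omega F^{\otimes t})\ge\big(\delta^{1-\alpha}L_d^{-r^2}\big)^t=(2K\delta)^t .
\]
The number $t$ is a power of two, and both $r^J$ and $\delta^{-1}$ are $L_d^{O(1)}$. Proposition~\ref{pr:product} therefore applies once $m\ge L_d^C$ for a large enough $C$. It gives $2\delta\le h(F)\le\delta+h(P)$. Thus $h(P)\ge\delta$, which is at least $L_d^{-C}$ when $C$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:product}]
The proof rests on the following statement about a single block $x$, proved in the Appendix.

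\begin{lemma}\label{le:gauss}
Let $W_1,W_2,\dots$ be finitely many symmetric matrices acting on $(\RR^d)^{\otimes\ell}$, and put
\[
Y(x)=\big(\langle x^{\otimes\ell},W_\nu x^{\otimes\ell}\rangle\big)_\nu,\qquad
V(x)=\Big\langle x^{\otimes\ell},\sum_\nu W_\nu^2\,x^{\otimes\ell}\Big\rangle .
\]
If $n\ge2\ell$ and $j$ is a power of two, then every $\pE\in\cP_{n+2j\ell}$ satisfies
\[
\pE\|Y\|^2\le11\max_{\pE'\in\cP_n}\|\pE'Y\|^2+\frac{11\log(2d^\ell)}j\max_{\pE'\in\cP_n}\pE'V .
\]
\end{lemma}

Write $f=\langle\xi,F\xi\rangle$. For $a\le n$, let $H_a(n)$ be the maximum of $\pE f^a$ over all products $\pE$ of $r$ elements of $\cP_n$. This quantity is nonincreasing in $n$. Since $\pE f^a=\tr(\rho_aF^{\otimes a})$, it lies in $[\delta^a,1]$. For a product pseudo-expectation, $\rho_1$ is a convex combination of matrices $\xi\xi^\top$ with $\xi$ a product vector. Hence $H_1(n)=h(F)$.

Put $\ell=\lceil2t^2/\delta\rceil$, let $j$ be the least power of two that is at least $4r\,11^r\log(2d^\ell)$, and put $\Delta=2j\ell$. We claim that for $1\le a\le t/2$ and $n\ge3\ell$,
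\begin{equation}\label{eq:double}
H_{2a}(n+\Delta)\le11^rH_a(n)^2+\tfrac12H_{2a}(n).
\end{equation}

\medskip\noindent\textbf{A representation of $f^a$ with small second moment.}
On $\ell$ copies of $(\RR^d)^{\otimes r}$, let $F_A$ act as $F$ on the copies in $A\subset[\ell]$ and as the identity on the others. Consider the $U$-statistic \citep{Hoeffding48}
\[
G=\binom\ell a^{-1}\sum_{|A|=a}F_A,\qquad g=\langle\xi^{\otimes\ell},G\,\xi^{\otimes\ell}\rangle .
\]
Modulo the sphere constraints, $g=f^a$. Two independent uniformly random subsets of size $a$ share exactly $i$ elements with probability $\pi_i\le\binom ai(a/\ell)^i\le(\delta/2)^i$. Moreover $F^2\otimes I\preceq\delta^{-1}F\otimes F$. Every product pseudo-expectation of level $n$ therefore satisfies
\begin{align}
\pE\langle\xi^{\otimes\ell},G^2\xi^{\otimes\ell}\rangle
&=\sum_{i=0}^a\pi_i\tr\Big(\rho_{2a}\big[(F^2\otimes I)^{\otimes i}\otimes F^{\otimes(2a-2i)}\big]\Big)\notag\\
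&\le\sum_{i=0}^a2^{-i}\,\pE f^{2a}\ \le\ 2H_{2a}(n).\label{eq:G2}
\end{align}

\medskip\noindent\textbf{Averaging one block at a time.}
Fix $\pE_1,\dots,\pE_r\in\cP_{n+\Delta}$, and write $\cL_i=\pE_{i+1}\times\cdots\times\pE_r$, with $\cL_r$ the identity on constants. We shall choose $\pE_1',\dots,\pE_r'\in\cP_n$ in turn so that the polynomials $g_0=g$ and $g_i=\pE_i'g_{i-1}$ satisfy
\begin{equation}\label{eq:step}
\cL_{i-1}[g_{i-1}^2]\le11\,\cL_i[g_i^2]+\frac{22\log(2d^\ell)}jH_{2a}(n).
\end{equation}

Suppose that $\pE_1',\dots,\pE_{i-1}'$ have been chosen. Order the tensor factors by block, so that $\xi^{\otimes\ell}=\bigotimes_qx_q^{\otimes\ell}$. Write
\[
\bigotimes_{q<i}\pE_q'(x_qx_q^\top)^{\otimes\ell}=\sum_b\psi_b\psi_b^\top,\qquad
z=\bigotimes_{q>i}x_q^{\otimes\ell},\qquad Z_b=\psi_b\otimes I\otimes z ,
\]
where empty tensor products equal $1$. Then $\sum_bZ_b^\top Z_b=\|z\|^2I$. The symmetric matrix $B=\sum_bZ_b^\top GZ_b$ acts on $(\RR^d)^{\otimes\ell}$, and
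\[
g_{i-1}=\langle x_i^{\otimes\ell},Bx_i^{\otimes\ell}\rangle .
\]
Its entries are polynomials of degree $2\ell$ in each of $x_{i+1},\dots,x_r$. We have the identity
\[
\sum_b(GZ_b-Z_bB)^\top(GZ_b-Z_bB)=\sum_bZ_b^\top G^2Z_b-2B^2+\|z\|^2B^2 .
\]
The entries of $GZ_b-Z_bB$ have degree at most $3\ell\le n$ in each block. Applying $\cL_i$ gives
\begin{equation}\label{eq:kadison}
\cL_i[B^2]\preceq\cL_i\Big[\sum_bZ_b^\top G^2Z_b\Big].
\end{equation}

The form $(\varphi,\varphi')\mapsto\cL_i[\varphi\varphi']$ is positive semidefinite on the polynomials of degree at most $2\ell$ in each of $x_{i+1},\dots,x_r$. Let $(e_\nu)$ be an orthonormal basis modulo its null space, and apply Lemma~\ref{le:gauss} to $\pE_i$ and the matrices $W_\nu=\cL_i[e_\nu B]$. By Parseval's identity,
\[
\|Y(x_i)\|^2=\cL_i[g_{i-1}^2],\qquad \|\pE'Y\|^2=\cL_i\big[(\pE'g_{i-1})^2\big],\qquad \sum_\nu W_\nu^2=\cL_i[B^2].
\]
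By \eqref{eq:kadison} and \eqref{eq:G2}, every $\pE'\in\cP_n$ satisfies
\[
\pE'V\le\big(\pE_1'\times\cdots\times\pE_{i-1}'\times\pE'\times\cL_i\big)\langle\xi^{\otimes\ell},G^2\xi^{\otimes\ell}\rangle\le2H_{2a}(n).
\]
Taking for $\pE_i'$ a maximizer of $\|\pE'Y\|$, we obtain \eqref{eq:step}.

Now $\cL_0[g_0^2]=\cL_0[f^{2a}]$, and $g_r$ is a number in $[0,H_a(n)]$. Chaining \eqref{eq:step} yields
\[
\cL_0[f^{2a}]\le11^rH_a(n)^2+\frac{2r\,11^r\log(2d^\ell)}jH_{2a}(n).
\]
By the choice of $j$, this proves \eqref{eq:double}.

\medskip\noindent\textbf{Doubling.}
Let $w=\lceil t\log_2(1/\delta)\rceil$, so that $2^{-w}\le\delta^{2a}\le H_a(n)^2$. Applying \eqref{eq:double} $w$ times, and using that $H_a$ is nonincreasing and $H_{2a}\le1$, we get
\[
H_{2a}(n+w\Delta)\le2\cdot11^rH_a(n)^2+2^{-w}\le KH_a(n)^2,\qquad K:=3\cdot11^r .
\]
Equivalently, $KH_{2a}(n+w\Delta)\le(KH_a(n))^2$. Starting from $a=1$ and $n=3\ell$, we conclude that
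\[
KH_t\big(3\ell+w\Delta\log_2t\big)\le\big(K\,h(F)\big)^t .
\]
The level on the left is bounded by a polynomial in $t$, $\delta^{-1}$ and $\log d$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:init}]
We use the following result of \citet[Theorem~5.1]{BKS15}. Let $c$ be an unknown unit vector, and suppose that $\pE\in\cP_{j+1}$ satisfies $\pE\langle c,x\rangle^{2j}\ge e^{-2j\varepsilon}$. Then a randomized algorithm, given $\pE$ and running in time $d^{O(j)}$, outputs with probability at least $2^{-2j/\mathrm{poly}(\varepsilon)}$ a unit vector $c'$ with $|\langle c,c'\rangle|\ge1-O(\varepsilon)$.

Let $\delta>0$ be small in terms of $p$ and $\eta$. Constants in $O(\delta)$ and $O(\sqrt\delta)$ below depend on $p$ only. Let $C=C(r,\delta^2)$ be the constant of Theorem~\ref{th:bss}, let $j$ be the least power of two that is at least $\delta^{-1}\log d$, and let $m=\max\{\lceil L_d^C\rceil,j+1\}$. Write $M=M(\sX)$, $M_0=M(\sT)$ and $N=M-M_0$, and let $\kappa\le L_d^{-C_1}$ be as in Proposition~\ref{pr:matricize}. We take $C_1$ so large that
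\begin{equation}\label{eq:kappa}
3\kappa\le\delta^2\qquad\text{and}\qquad(3\kappa/\delta)^2<L_d^{-C}.
\end{equation}

\medskip\noindent\textbf{The relaxation.}
By \eqref{eq:compare}, $\lambda_1$ lies between $\frac12d^{-p/2}\|\sX\|_F$ and $2\|\sX\|_F$. A computable geometric grid of $O(\delta^{-1}p\log d)$ points therefore contains a number $\theta$ with
\[
(1-2\delta)\mu_1\le\theta\le(1-\delta)\mu_1 .
\]
The algorithm tries every grid point, and we analyze this one.

Let $P$ and $P'$ be the projections onto the right and left singular vectors of $M$ with singular value at least $\theta$. Then $(I-P')M=M(I-P)$, and this matrix has norm at most $\theta$. Apply $I-P'$ to $M\xi_1=\mu_1\zeta_1+N\xi_1$, and apply $I-P$ to $M^\top\zeta_1=\mu_1\xi_1+N^\top\zeta_1$. By Proposition~\ref{pr:matricize}, the larger number $e$ among $\|(I-P)\xi_1\|$ and $\|(I-P')\zeta_1\|$ satisfies $\mu_1e\le\theta e+3\kappa\mu_1$. Hence $e\le3\kappa/\delta\le\delta$, and $h(P)\ge(1-\delta)^2$.

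The algorithm computes a pseudo-expectation $\pE$ that attains $h_m(P)$. For a matrix $A$ put
\[
[A]=\|A\rho_1^{1/2}\|_F=\big(\pE\|A\xi\|^2\big)^{1/2}.
\]
This is a seminorm with $[I]=1$ and $[BA]\le\|B\|\,[A]$. We have just shown that $[P]\ge1-\delta$.

\medskip\noindent\textbf{The noise is avoided.}
Let $Q$ be the projection onto the right singular vectors of $N$ with singular value greater than $\delta\mu_1$. It is used only in the analysis. Every product vector satisfies
\[
\|Q\xi\|\le\|N\xi\|/(\delta\mu_1)\le3\kappa/\delta .
\]
By \eqref{eq:kappa} and Theorem~\ref{th:bss}, $h_m(Q)<\delta^2$, so $[Q]\le\delta$. Since $M^\top M\succeq\theta^2P$,
\[
[M(I-Q)]\ge\theta\,[P(I-Q)]\ge\theta(1-2\delta)\ge(1-4\delta)\mu_1 .
\]
Also $[N(I-Q)]\le\delta\mu_1$ and $[M_0Q]\le\delta\mu_1$. From $M_0=M(I-Q)-N(I-Q)+M_0Q$ we obtain
\begin{equation}\label{eq:M0large}
[M_0]\ge(1-6\delta)\mu_1 .
\end{equation}

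\medskip\noindent\textbf{One component carries a large moment.}
In the notation of \eqref{eq:M0}, put $b_{qk}=\langle a_k^{(q)},x_q\rangle$ and
\[
A_i=\sum_{k=1}^d\pE\Big[b_{1k}^2\Big(\mu_k\prod_{q=2}^rb_{qk}\Big)^{2i}\Big].
\]
Then $A_0=1$ and $A_1=[M_0]^2$. The Cauchy--Schwarz inequality gives $A_i^2\le A_0A_{2i}$, so $A_j\ge A_1^j$. Since $d^{-1/(2j)}\ge1-\delta$, it follows from \eqref{eq:M0large} that for some $k$
\[
\mu_k^{2j}\;\pE\Big[b_{1k}^2\prod_{q=2}^rb_{qk}^{2j}\Big]\ge\big((1-7\delta)\mu_1\big)^{2j}.
\]
Modulo the sphere constraint, $1-b_{qk}^2$ is a sum of squares of linear forms. Deleting a factor $b_{qk}^2$ thus cannot decrease the left side. We conclude that
\[
\mu_k\ge(1-7\delta)\mu_1\qquad\text{and}\qquad \pE\,b_{qk}^{2j}\ge(1-7\delta)^{2j}\quad(2\le q\le r).
\]

\medskip\noindent\textbf{Rounding.}
Let $\Omega=\{2,\dots,s\}$ if $p$ is even and $\Omega=\{1,\dots,s\}$ if $p$ is odd. The vectors $a_k^{(2)},\dots,a_k^{(r)}$ include all $u_k^{(q)}$ with $q\in\Omega$. Run the algorithm of \citet{BKS15} independently on the corresponding marginals of $\pE$. With probability at least $d^{-C'}$, where $C'$ depends on $p$ and $\delta$, we obtain unit vectors with
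\begin{equation}\label{eq:rough}
|\langle v^{(q)},u_k^{(q)}\rangle|\ge1-O(\delta)
\end{equation}
for all $q\in\Omega$.

Contract $\sX$ with these vectors. The result has order $s+1$. It equals $\sum_i\beta_i\bigotimes_{q\notin\Omega}u_i^{(q)}$ plus a tensor of spectral norm at most $\|\sE\|$, where $|\beta_k|\ge(1-O(\delta))\lambda_1$ and $|\beta_i|\le O(\sqrt\delta)\lambda_1$ for $i\ne k$. For $q\notin\Omega$, let $v^{(q)}$ be the leading left singular vector of its matricization along mode $q$. By \eqref{eq:compare}, the noise in this matrix has norm at most $d^{(s-1)/2}\|\sE\|\le\kappa\lambda_1$. So \eqref{eq:wedin} shows that \eqref{eq:rough} holds for $q\notin\Omega$ too.

For the resulting product vector $v$, the terms of $\sT$ other than the $k$th contribute at most $O(\delta)\lambda_1$ to $|\langle\sT,v\rangle|$, by the Cauchy--Schwarz inequality in two of the modes. Hence $|\langle\sX,v\rangle|\ge(1-O(\delta))\lambda_1\ge(1-\eta)\lambda_1$. The algorithm repeats the rounding $\lceil2d^{C'+1}\rceil$ times for each grid point. It returns the candidate with the largest $|\langle\sX,v\rangle|$, with its sign adjusted. The failure probability is at most $e^{-2d}\le4^{-d}$. The running time is $d^{O(m)}$, which is at most $\exp(L_d^{C_1})$ after enlarging $C_1$.
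\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $\delta_0=1/(10p)$. We need two lemmas, proved in the Appendix. In both, $\sX=\sT+\sE$ with $\sT$ odeco and $\|\sE\|\le\sigma$.

\begin{lemma}\label{le:refine}
Suppose that $\lambda_k\ge100p\,\sigma$, and that unit vectors $v^{(1)},\dots,v^{(p)}$ satisfy $\langle v^{(q)},u_k^{(q)}\rangle\ge\sqrt{1-\delta_0^2}$ for all $q$. From $\sX$ and these vectors one can compute in polynomial time a number $\hat\lambda_k$ and unit vectors $\bar u_k^{(q)}$ with
\begin{equation}\label{eq:refined}
|\hat\lambda_k-\lambda_k|\le5p\,\sigma,\qquad \|\bar u_k^{(q)}-u_k^{(q)}\|\le4\sigma/\lambda_k\quad(1\le q\le p).
\end{equation}
\end{lemma}

\begin{lemma}\label{le:orth}
Suppose that $\lambda_k\ge100p\,\sigma$ and that \eqref{eq:refined} holds for all $k$ in a set $S$. From these estimates and $\sigma$ one can compute in polynomial time orthonormal families $(\hat u_k^{(q)})_{k\in S}$, $1\le q\le p$, with $\|\hat u_k^{(q)}-u_k^{(q)}\|\le18\sigma/\lambda_k$. The tensor $\hat\sT=\sum_{k\in S}\hat\lambda_k\bigotimes_q\hat u_k^{(q)}$ satisfies $\|\hat\sT-\sT_S\|\le23p\,\sigma$.
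\end{lemma}

Let $\eta=\delta_0^2/12$, let $C_1$ be the constant of Proposition~\ref{pr:init} for this $\eta$, and put
\[
\sigma'=24p\,\sigma,\qquad \Theta=2\eta^{-1}L_d^{C_1}d^{(p-2)/4}\sigma' .
\]
The algorithm starts from $\hat\sT=0$ and performs at most $d$ rounds of the following steps.
\begin{enumerate}
\item Apply Proposition~\ref{pr:init} to $\sR=\sX-\hat\sT$ to get a product vector $v$. If $\langle\sR,v\rangle<\Theta$, stop.
\item Apply Lemma~\ref{le:refine} to $\sX$ and $v$, and add the result to the list of refined estimates.
\item Apply Lemma~\ref{le:orth} to the whole list to get a new $\hat\sT$.
\end{enumerate}
If a step cannot be carried out, the algorithm returns the current $\hat\sT$. The running time is $\exp(L_d^{O(1)})$. With probability at least $1-d\,4^{-d}\ge1-2^{-d}$, every call in Step~1 for which the hypothesis of Proposition~\ref{pr:init} holds is successful. We work on this event.

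We show by induction that the list is always indexed by a set $S$ that meets the hypotheses of Lemma~\ref{le:orth}. This is trivial at the start. If it holds at the beginning of a round, then
\[
\sR=\sT_{[d]\setminus S}+\sE',\qquad\|\sE'\|\le\sigma' .
\]
Let $\lambda_*=\max_{k\notin S}\lambda_k$. If $\lambda_*\ge\Theta/2$, then Proposition~\ref{pr:init} applies and gives $\langle\sR,v\rangle\ge(1-\eta)\lambda_*$. In particular, the algorithm can stop in Step~1 only if $\lambda_*<2\Theta$.

Suppose that it does not stop. Then $\lambda_*\ge\Theta-\sigma'\ge\Theta/2$, so $\sigma'\le\eta\lambda_*$. With $c_{qk}=\langle v^{(q)},u_k^{(q)}\rangle$, we get
\begin{equation}\label{eq:value}
\sum_{k\notin S}\lambda_k\prod_qc_{qk}\ge(1-2\eta)\lambda_* .
\end{equation}
We now argue as in \citet{AY20}. H\"older's inequality gives $\sum_k\prod_q|c_{qk}|^{2/p}\le1$, so some $k\notin S$ satisfies
\[
\lambda_k\prod_q|c_{qk}|^{1-2/p}\ge(1-2\eta)\lambda_* .
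\]
It follows that $\lambda_k\ge\Theta/4\ge100p\,\sigma$. Since $1-2/p\ge1/3$, it also follows that $c_{qk}^2\ge(1-2\eta)^6\ge1-\delta_0^2$ for every $q$. The other terms in \eqref{eq:value} add up to at most $\delta_0^2\lambda_*$ in absolute value, so $\prod_qc_{qk}>0$. Changing the signs of an even number of the vectors $u_k^{(1)},\dots,u_k^{(p)}$ leaves $\sT$ unchanged, so we may assume that every $c_{qk}$ is positive. Lemma~\ref{le:refine} now applies to this $k$, and the induction continues with $S\cup\{k\}$.

At the end, either $S=[d]$ or $\lambda_*<2\Theta$. This gives \eqref{eq:S} for a suitable $C$. The remaining assertions are those of Lemmas~\ref{le:refine} and~\ref{le:orth}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:svd}]
The unit sphere has a $1/(2p)$-net of at most $(1+4p)^d$ points. The norm $\|\sG\|$ is at most twice the maximum of $|\langle\sG,v\rangle|$ over products of net points. A union bound gives $\|\sG\|\le C'\sqrt d$ with probability at least $1-2^{-d}$, where $C'$ depends on $p$ only. Apply Theorem~\ref{th:main} with $\sigma=(C'+1)\sqrt d$.
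\end{proof}

\appendix
\section*{Appendix -- Proofs of Lemmas \ref{le:gauss}, \ref{le:refine} and \ref{le:orth}}

\begin{proof}[Proof of Lemma~\ref{le:gauss}]
Put
\[
\beta=\max_{\pE'\in\cP_n}\|\pE'Y\|,\qquad \tau=\max_{\pE'\in\cP_n}\pE'V,\qquad \phi(\gamma)=\max_{\pE'\in\cP_n}|\langle\gamma,\pE'Y\rangle| .
\]
The function $\phi$ is $\beta$-Lipschitz. We bound the $2j$th moment of $\phi$ at a standard Gaussian vector $\gamma$ from below and from above.

\medskip\noindent\textbf{Lower bound.}
Fix $\gamma$ and a number $c>\phi(\gamma)$, and let $y=\langle\gamma,Y\rangle$, a polynomial of degree $2\ell$. Let $\varphi$ be a polynomial of degree at most $2j\ell$. If $\pE\varphi^2>0$, the functional $\psi\mapsto\pE[\varphi^2\psi]/\pE\varphi^2$ belongs to $\cP_n$. If $\pE\varphi^2=0$, then $\pE[\varphi^2y]=0$ by the Cauchy--Schwarz inequality. In either case $\pE[(c\pm y)\varphi^2]\ge0$. Now use the identity
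\[
2c(c^2-y^2)=(c+y)^2(c-y)+(c-y)^2(c+y)
\]
with $\varphi=(c\pm y)y^i$ for $0\le i<j$. It gives $\pE y^{2i+2}\le c^2\,\pE y^{2i}$, and hence $\pE y^{2j}\le\phi(\gamma)^{2j}$.

Averaging over $\gamma$, and using $\EE\langle\gamma,Y\rangle^{2j}=(2j-1)!!\,\|Y\|^{2j}$ and $(2j-1)!!\ge(j/e)^j$, we obtain
\begin{equation}\label{eq:lower}
\big(\EE\phi^{2j}\big)^{1/(2j)}\ge\sqrt{j/e}\;\big(\pE\|Y\|^2\big)^{1/2}.
\end{equation}

\medskip\noindent\textbf{Upper bound.}
Write $W_\gamma=\sum_\nu\gamma_\nu W_\nu$ and $\Sigma=\sum_\nu W_\nu^2$. For $\pE'\in\cP_n$, the matrix $\rho=\pE'(xx^\top)^{\otimes\ell}$ is positive semidefinite with trace one. It satisfies $\langle\gamma,\pE'Y\rangle=\tr(\rho W_\gamma)$ and $\tr(\rho\Sigma)\le\tau$. Since $\tr(\rho H)\le\log\tr e^H$ for every symmetric $H$, we have for all $\theta>0$
\[
\exp\Big(\theta\phi(\gamma)-\frac{\theta^2\tau}2\Big)\le\sum_\pm\tr\exp\Big(\pm\theta W_\gamma-\frac{\theta^2}2\Sigma\Big).
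\]
By Lieb's concavity theorem, $\EE\tr\exp(H+X)\le\tr\exp(H+\log\EE e^X)$ for a fixed symmetric $H$ and a random symmetric $X$ \citep[Corollary~3.3]{Tropp12}. Apply this once for each $\nu$, with $\log\EE e^{\pm\theta\gamma_\nu W_\nu}=\theta^2W_\nu^2/2$. The right side above then has expectation at most $2d^\ell$. Jensen's inequality and optimization over $\theta$ give
\[
\EE\phi\le\sqrt{2\tau\log(2d^\ell)} .
\]

Gaussian concentration gives $\mathbb P(\phi-\EE\phi>z)\le e^{-z^2/(2\beta^2)}$ for $z>0$ \citep[Theorem~5.6]{BLM13}. Integrating, $\EE(\phi-\EE\phi)_+^{2j}\le(2\beta^2)^jj!\le(2j\beta^2)^j$. Therefore
\begin{equation}\label{eq:upper}
\big(\EE\phi^{2j}\big)^{1/(2j)}\le\sqrt{2\tau\log(2d^\ell)}+\beta\sqrt{2j}.
\end{equation}
Combining \eqref{eq:lower} and \eqref{eq:upper}, we get
\[
\pE\|Y\|^2\le4e\Big(\beta^2+\frac{\tau\log(2d^\ell)}j\Big).
\]
Since $4e<11$, the lemma follows.
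\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:refine}]
We construct $\bar u_k^{(1)}$. The other vectors are obtained by permuting the modes. For $x\in\RR^d$ consider the $d\times d$ matrix
\[
A(x)=\sX\times_3x\times_4v^{(4)}\cdots\times_pv^{(p)},
\]
and let $\Pi=I-v^{(1)}(v^{(1)})^\top$. Let $x$ solve the convex program
\[
\text{minimize }\|\Pi A(x)\|\quad\text{subject to}\quad\|x\|\le1,\quad\langle x,v^{(3)}\rangle\ge\sqrt{1-\delta_0^2}.
\]
The point $u_k^{(3)}$ is feasible, and its objective value is at most $\delta_0\lambda_k+\sigma$. At the minimizer, $A(x)$ is within $\sigma$ in operator norm of
\[
A_0=\sum_i\beta_i\,u_i^{(1)}(u_i^{(2)})^\top,\qquad \beta_i=\lambda_i\langle x,u_i^{(3)}\rangle\prod_{q\ge4}\langle v^{(q)},u_i^{(q)}\rangle .
\]
So $\|\Pi A_0\|\le\delta_0\lambda_k+2\sigma$. For $i\ne k$ we have $|\langle v^{(1)},u_i^{(1)}\rangle|\le\delta_0$, and thus
\[
|\beta_i|\sqrt{1-\delta_0^2}\le\|\Pi A_0u_i^{(2)}\|\le\delta_0\lambda_k+2\sigma .
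\]
This gives $|\beta_i|\le0.05\lambda_k$. The constraints imply $\langle x,u_k^{(3)}\rangle\ge1-2\delta_0^2$, so $\beta_k\ge(1-p\delta_0^2)\lambda_k\ge0.99\lambda_k$.

Let $\bar u_k^{(1)}$ be the leading left singular vector of $A(x)$, with sign such that $\langle\bar u_k^{(1)},v^{(1)}\rangle>0$. By \eqref{eq:wedin}, the sine of its angle with $u_k^{(1)}$ is at most $2\sigma/(0.9\lambda_k)$. Both angles to $u_k^{(1)}$ are small, so the sign is correct, and $\|\bar u_k^{(1)}-u_k^{(1)}\|\le4\sigma/\lambda_k$.

Once all the $\bar u_k^{(q)}$ are known, set
\[
\hat\lambda_k=\|A(x)\|/\bar c,\qquad \bar c=\langle x,\bar u_k^{(3)}\rangle\prod_{q\ge4}\langle v^{(q)},\bar u_k^{(q)}\rangle .
\]
Then $|\bar c-\beta_k/\lambda_k|\le4p\sigma/\lambda_k\le0.04$, so $\bar c\ge0.95$. Also $\big|\|A(x)\|-\beta_k\big|\le\sigma$. Hence
\[
|\hat\lambda_k-\lambda_k|\le(1+4p)\sigma/0.95\le5p\,\sigma .\qedhere
\]
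\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:orth}]
Put $\varepsilon_k=5\sigma/\hat\lambda_k$. By \eqref{eq:refined}, $4\sigma/\lambda_k\le\varepsilon_k\le6\sigma/\lambda_k$. Fix a mode and omit it from the notation. Find a matrix $B$ with columns $(b_k)_{k\in S}$ such that
\[
\|B\|\le1,\qquad\langle b_k,\bar u_k\rangle\ge1-\varepsilon_k^2/2\quad(k\in S).
\]
This is a convex feasibility problem, and $b_k=u_k$ is a solution. Every solution satisfies $\|b_k-\bar u_k\|\le\varepsilon_k$ and $\|b_k\|^2\ge1-\varepsilon_k^2$.

Let $B=\hat UH$ be a polar decomposition, where $\hat U$ has orthonormal columns $\hat u_k$ and $0\preceq H\preceq I$. Since $(I-H)^2\preceq I-H^2$,
\[
\|\hat u_k-b_k\|^2=\big((I-H)^2\big)_{kk}\le1-\|b_k\|^2\le\varepsilon_k^2 .
\]
Therefore $\|\hat u_k-u_k\|\le3\varepsilon_k\le18\sigma/\lambda_k$.

Finally, pass from $\hat\sT$ to $\sT_S$ by first replacing each $\hat\lambda_k$ with $\lambda_k$, and then replacing the vectors one mode at a time. The first change is an odeco tensor of spectral norm at most $5p\,\sigma$. Each of the other $p$ changes has the vectors $\lambda_k(\hat u_k^{(q)}-u_k^{(q)})$, of length at most $18\sigma$, in one mode, and orthonormal families in the remaining $p-1\ge2$ modes. By the Cauchy--Schwarz inequality in two of those modes, its spectral norm is at most $18\sigma$. The total is at most $23p\,\sigma$.
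\end{proof}

\end{document}
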